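\documentclass[11pt]{amsart}
\usepackage{amssymb,amsmath}
\numberwithin{equation}{section}

\newcommand{\ep}{\varepsilon}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\dv}{\operatorname{div}}
\newcommand{\Var}{\operatorname{Var}}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{prop}[theorem]{Proposition}

\begin{document}

\title[Motion by curvature under a noise of fixed strength]
{Motion by curvature under a space-time noise of fixed strength, and the stochastic Allen--Cahn equation}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We study a closed planar interface that moves by its curvature and is transported by an isotropic Gaussian velocity field, white in time and with correlation length $\ell$ in space. The amplitude of the field does not tend to zero with $\ell$, and the interface is free to fold. We prove that, for amplitudes below a threshold independent of $\ell$, the interface converges as $\ell\to0$ to the deterministic curve shortening flow, at an algebraic rate. The limiting mobility is exactly one, although the same field gives a passive scalar an eddy diffusivity of order one. As a consequence we identify the motion of the transition layers of the Allen--Cahn equation driven by a mild version of this noise, for unprepared initial data, when the thickness of the layers tends to zero first. The proof is an induction on scales, based on the retraction of folds and on an exact balance law for the enclosed area.
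\end{abstract}

\maketitle

\section{Introduction}\label{s:intro}

We consider the Allen--Cahn equation in the plane with a random transport term,
\begin{equation}\label{AC}
\partial_t u+b^\ep(t,x)\cdot\nabla u=\Delta u+\frac1{\ep^2}f(u),\qquad u(0,x)=u_0(x),
\end{equation}
together with the law of motion of its transition layers,
\begin{equation}\label{law}
V=\kappa+\sigma\,n\cdot\dot W^\ell(t,x).
\end{equation}
Here $f$ is a balanced bistable nonlinearity, $V$ is the velocity along the inward normal $n$, and $\kappa$ is the curvature. The field $\dot W^\ell$ is white in time, with spatial covariance $Q((x-x')/\ell)$. The drift $b^\ep$ is a mild noise, that is, an approximation of $\sigma\dot W^\ell$ which is regular in time.

Alfaro, Antonopoulou, Karali and Matano \cite{AAKM} describe the generation and the motion of Allen--Cahn layers under an additive mild noise that is uniform in space. They point out that the motion under a noise depending on the position was unknown. The fluctuations that motivate these models \cite{KO,Spohn} not only depend on the position, but have a short correlation length and a strength that does not vanish. Our aim is to find the motion of the interface in this regime, namely as $\ell\to0$ with $\sigma$ fixed.

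The change of variables $(t,x)\mapsto(t/\ell^2,x/\ell)$ removes $\ell$ from \eqref{law}. The problem is therefore to find the large-scale behaviour of one fixed stochastic evolution. A macroscopic curve visits about $\ell^{-3}$ space-time correlation cells, so it meets large fluctuations of the noise however small $\sigma$ is. One cannot assume that it remains a graph over a smooth curve, or that its curvature remains bounded.

Our main result says that there is a threshold $\sigma_0>0$, independent of $\ell$, below which the solution of \eqref{law} stays within $\mathcal O(\ell^\theta)$ of the solution of
\begin{equation}\label{CSF}
V=\kappa ,
\end{equation}
for some $\theta>0$ and with probability close to one. We deduce that \eqref{CSF} governs the layers of \eqref{AC} when first $\ep\to0$ and then $\ell\to0$. The proof uses in an essential way that the dimension is two and that the noise acts by transport. It does not cover an additive noise of fixed strength.

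\subsection{Assumptions}\label{ss:assumptions}

Let $\xi$ be an $\R^m$-valued space-time white noise on $[0,\infty)\times\R^2$. Let $g$ be a smooth $2\times m$ matrix-valued function supported in the unit disc, and set
\[
W(t,x):=\int_{[0,t]\times\R^2}g(x-y)\,\xi(ds,dy),\qquad W^\ell(t,x):=\ell\,W(t/\ell^2,x/\ell).
\]
Then $\E[W^\ell(t,x)\otimes W^\ell(t,x')]=t\,Q((x-x')/\ell)$, with $Q$ smooth and compactly supported. We assume that the noise is isotropic:
\begin{equation}\label{iso}
Q(Ox)=O\,Q(x)\,O^{T}\quad\text{for every rotation }O.
\end{equation}
In particular $Q(0)=2\nu I$ for some $\nu\ge0$. The field may be compressible or not. Examples are the gradient and the rotated gradient of a scalar white noise convolved with a radial kernel.

By a \emph{domain} we always mean a bounded open set whose boundary is one smooth embedded closed curve. We fix a domain $\Omega_0$ with boundary $\Gamma_0$, and a function $\chi\in C_c^\infty(\R^2)$ equal to $1$ near the convex hull of $\Gamma_0$. Let $\phi_t$ be the flow of
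\begin{equation}\label{flow}
d\phi_t(x)=\sigma\,(\chi W^\ell)(\circ dt,\phi_t(x)),\qquad \phi_0(x)=x .
\end{equation}
It consists of smooth diffeomorphisms and is continuous in $t$ in every $C^k$ norm \cite{Kunita}. The cutoff $\chi$ only keeps the level-set equation below in a compact region.

The remaining assumptions concern \eqref{AC} alone. The function $f$ is $C^2$, has exactly three zeros $a_-<a<a_+$, and satisfies
\[
f'(a_\pm)<0<f'(a),\qquad \int_{a_-}^{a_+}f(u)\,du=0 .
\]
The initial value $u_0$ is bounded, continuous and independent of $\ep$ and $\ell$. It satisfies $u_0<a$ in $\Omega_0$, $u_0>a$ outside $\overline{\Omega_0}$, and $\liminf_{|x|\to\infty}u_0>a$.

For each $\ell$, the mild noise $b^\ep$ is a random vector field, continuous in $t$, smooth in $x$ and supported in the support of $\chi$. Writing $\phi^\ep_t$ for its flow, we assume that for some $\gamma\in(0,1)$ and every $T$,
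\begin{equation}\label{mild}
\ep^\gamma\sup_{t\le T}\|b^\ep(t)\|_{C^1}\to0,\qquad \sup_{t\le T}\|\phi^\ep_t-\phi_t\|_{C^2}\to0
\end{equation}
in probability as $\ep\to0$. The model case is the derivative of a mollification in time of $\sigma\chi W^\ell$, as in \cite{Weber,AAKM}; the second condition is then the Wong--Zakai property.

\subsection{Macroscopic and microscopic noises}\label{ss:earlier}

For a spatially uniform mild noise, stochastic motion by mean curvature was derived from the Allen--Cahn equation by Funaki \cite{Fun99} and Weber \cite{Weber}. The thickness and the profile of the layers were obtained in \cite{AAKM}, and Lions and Souganidis \cite{LS} proved convergence past singularities. Xu and Zhou \cite{XZ} recently treated, for short times, a noise that depends smoothly on the position. The law \eqref{law} with a fixed smooth noise goes back to Yip \cite{Yip}, and R\"oger and Weber \cite{RW} proved tightness for the corresponding Allen--Cahn equation. In all these works the noise varies on the macroscopic scale.

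For a microscopic noise of fixed strength, motion by curvature with an effective mobility is predicted by the theory of Spohn \cite{Spohn}. It has been proved for height functions, as in the work of Funaki and Spohn \cite{FS}, and for lattice curves made of monotone pieces, as in the zero-temperature Ising model \cite{LST} and the contour dynamics of \cite{Dag}. Forced mean curvature flow has been homogenized in the ballistic scaling \cite{AC,Fel}, where the limit is of first order. The KPZ limit of \cite{GHM} concerns graphs in an environment whose strength tends to zero. We know of no earlier derivation of motion by curvature, at a fixed noise strength, for an interface that is free to fold.

\subsection{Motivation and method}\label{ss:method}

The limit \eqref{CSF} is not the one suggested by the theory of transport noise. For divergence-free fields, letting $\ell\to0$ in a transport equation or a semilinear parabolic equation replaces the noise by the eddy diffusion $\nu\sigma^2\Delta$; see \cite{Gal,FGL}. Applied to \eqref{AC} at fixed $\ep$, this leads to $V=(1+\nu\sigma^2)\kappa$.

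A formal computation shows why a sharp interface behaves differently. For a graph $y=h(t,x)$, the It\^o drift of \eqref{law} is $(\arctan h_x)_x+\nu\sigma^2h_{xx}$. The noise creates microscopic slopes whose variance is $\nu\sigma^2$ to leading order. These reduce the mean of $(1+h_x^2)^{-1}$ to $1-\nu\sigma^2$, and the two corrections cancel. Our theorem shows that the cancellation is exact. The reason is that a stationary flow preserves area on average, while curvature removes it at the rate $2\pi$ from every closed curve, however rough.

To exploit this law one must show that the interface stays thin and becomes deterministic. We do so by induction on scales. Suppose that circles shrink almost as in \eqref{CSF} up to a certain radius. Using them as barriers, we show that folds retract, so that a larger circle remains a Lipschitz graph up to a small error. The area law then bounds the influence of each block of the noise, and the area in each angular sector concentrates. Isotropy and the area law determine its mean. This gives the statement at a larger radius.

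Several ideas are borrowed. The backward tracing of folds is a form of Angenent's intersection principle \cite{Ang}, and the time needed to remove folds in the deterministic flow is studied by Sobnack and Topping \cite{ST}. That order preservation and conservation of mass give an $L^1$ contraction is the observation of Crandall and Tartar \cite{CT}. An induction on scales in which isotropy eliminates the drift was used by Sznitman and Zeitouni \cite{SZ} for diffusions in a random environment. The passage from circles to general curves follows the consistency argument of Barles and Souganidis \cite{BS}.

\section{On stochastic motion by curvature}\label{s:smc}

\subsection{The level-set formulation}\label{ss:levelset}

Let $v_0$ be the signed distance to $\Gamma_0$, negative in $\Omega_0$ and truncated to $[-1,1]$. The level-set equation of \eqref{law} is
\begin{equation}\label{LS}
dv=|\nabla v|\dv\Big(\frac{\nabla v}{|\nabla v|}\Big)dt-\sigma\chi\,\nabla v\cdot\circ\, dW^\ell,\qquad v(0)=v_0 .
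\end{equation}
As usual for a transport noise \cite{CFO}, it is interpreted by composing with the flow. For a diffeomorphism $\psi$ and $\alpha\in\R$, put $\mathsf t=p^\perp/|D\psi(x)p^\perp|$ and
\[
F_{\psi,\alpha}(x,p,M):=\langle M\mathsf t,\mathsf t\rangle-\big\langle (D\psi)^{-1}D^2\psi[\mathsf t,\mathsf t],p\big\rangle+\alpha\,|(D\psi)^{-T}p| .
\]
This is the operator $|\nabla v|\dv(\nabla v/|\nabla v|)+\alpha|\nabla v|$, written for the function $v\circ\psi$. The vector $\mathsf t$ is bounded, homogeneous of degree zero in $p$ and Lipschitz in $x$. By the theory of geometric equations \cite{GGIS,BSS}, the problem
\begin{equation}\label{LS2}
\partial_t\hat v=F_{\phi_t,0}(x,\nabla\hat v,\nabla^2\hat v),\qquad \hat v(0)=v_0,
\end{equation}
satisfies the comparison principle for bounded semicontinuous sub- and supersolutions that are constant outside a ball, and has a unique continuous viscosity solution. We define
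\[
v^\ell(t,\cdot):=\hat v(t,\phi_t^{-1}(\cdot)),\qquad \Gamma^\ell_t:=\{x:\,v^\ell(t,x)=0\}.
\]

\begin{lemma}[Stability]\label{lem:stab}
Let $\psi^j_t$, $0\le t\le T$, be piecewise continuous paths of smooth diffeomorphisms, equal to the identity outside a fixed ball. Assume that $\psi^j_t\to\phi_t$ in $C^2$, uniformly in $t$, and that $\alpha_j\to0$. Let $\hat v^j$ solve \eqref{LS2} with $F_{\psi^j_t,\alpha_j}$ in place of $F_{\phi_t,0}$, successively on the intervals of continuity. Then $\hat v^j\to\hat v$ uniformly.
\end{lemma}

\begin{proof}
The functions $\hat v^j$ take values in $[-1,1]$ and equal $1$ outside a fixed ball. If $\tilde v_0$ is smooth and within $\eta$ of $v_0$, then $\tilde v_0\pm(\eta+Ct)$ are barriers for all $j$, with $C$ depending on $\tilde v_0$. At a discontinuity of $\psi^j$, the viscosity inequalities hold with the left limit of the coefficients. Since the coefficients converge uniformly, the upper and lower half-relaxed limits of $\hat v^j$ are a subsolution and a supersolution of \eqref{LS2} with initial value $v_0$. The comparison principle shows that they coincide with $\hat v$.
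\end{proof}

\subsection{A splitting scheme}\label{ss:scheme}

All our estimates are proved for a splitting scheme, uniformly in its time step. This allows us to work with smooth curves. In this subsection and in Sections \ref{s:folds}--\ref{s:induction} we take $\ell=1$ and omit the cutoff.

A \emph{schedule} is a partition of the time axis into intervals of a common length $h\le1$, with arbitrary phase, which are alternately called curvature intervals and noise intervals. During a curvature interval, the boundary of a domain moves by $V=2\kappa$. During a noise interval, it is transported by the flow of $\sqrt2\,\sigma W$. We write $\mathsf c(t)$ for twice the time spent in curvature intervals during $[0,t]$, so that $|\mathsf c(t)-t|\le1$.

By the theorems of Gage--Hamilton and Grayson \cite{GH,Gr}, a domain evolves into domains $\Omega_t$ until it shrinks to a point, at a time $t_{\rm ext}$. Afterwards we set $\Omega_t=\emptyset$. We parametrize $\partial\Omega_t$ by $\gamma(s,t)$, $s\in\R/\Z$, which moves normally during curvature intervals and follows the flow during noise intervals. Different domains always evolve with the same schedule and the same noise. The law of the evolution is invariant under translations and rotations. After a stopping time, it continues with a shifted schedule and an independent noise.

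\begin{lemma}[Properties of the scheme]\label{lem:scheme}
\hfill
\begin{enumerate}
\item[(a)] The relations $\overline{\Omega}\subset\Omega'$ and $\overline\Omega\cap\overline{\Omega'}=\emptyset$ are preserved in time.
\item[(b)] Let $\gamma$ be an evolving curve and $D_t$ an evolving domain, both present on $[t_0,t_1]$. Let $O_t$ denote either $D_t$ or $\R^2\setminus\overline{D_t}$. If $\gamma(s_1,t_1)\in O_{t_1}$, there is a path in $(\R/\Z)\times[t_0,t_1]$, from $(s_1,t_1)$ to $\{t=t_0\}$, along which $\gamma(s,t)\in O_t$.
\item[(c)] Let $I$ be a time interval and $S\subset\R^2$. On the event that $\partial\Omega_t$ stays at distance greater than $1$ from $S$ during $I$, the evolution is almost surely unchanged if $\xi$ is resampled on $I\times S$.
\item[(d)] We have $\E|\Omega_t|=|\Omega_0|-2\pi\,\E\,\mathsf c(t\wedge t_{\rm ext})$. If $\overline{\Omega^-}\subset\Omega^+$, where $\Omega^-$ may be empty, then $m_t:=|\Omega^+_t\setminus\Omega^-_t|$ satisfies
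\[
\E\, m_t\le m_0,\qquad \E\, m_t^2\le m_0^2+C\sigma^2t\,m_0 .
\]
\end{enumerate}
\end{lemma}

\begin{proof}
Part (a) is the avoidance principle during curvature intervals, and is obvious during noise intervals. Part (c) follows from pathwise uniqueness for the trajectories of a countable dense set of points of the curve.

For (b), let $G$ be the component of the relatively open set $\{(s,t):\gamma(s,t)\in O_t\}$ that contains $(s_1,t_1)$. Suppose that $G$ misses $\{t=t_0\}$, and let $t_*$ be the infimum of $t$ on $G$. Then $G$ has no point at time $t_*$, and $\gamma(s,t)\in\partial D_t$ on $\overline G\setminus G$. During a noise interval, the truth of $\gamma(s,t)\in O_t$ does not depend on $t$. Hence the times just after $t_*$ belong to a curvature interval.

Let $d$ be the signed distance to $\partial D_t$, positive in $O_t$. Near $\partial D_t$ it is smooth and satisfies $|\partial_td-2\Delta d|\le C|d|$. The maximum of $d\circ\gamma$ over the section of $\overline G$ at time $t$ tends to $0$ as $t\downarrow t_*$. At a positive maximum, the curve is tangent to a level line of $d$. With primes denoting derivatives in arclength, we have there
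\[
\partial_t(d\circ\gamma)=\partial_td+2(d\circ\gamma)''-2\Delta d\le C\,d\circ\gamma .
\]
So the maximum vanishes for $t$ close to $t_*$, which contradicts the definition of $t_*$.

For (d), recall that under $V=2\kappa$ every domain loses area at the rate $4\pi$. Thus $m_t$ does not increase during curvature intervals. During a noise interval, the Jacobian $J$ of the flow satisfies the It\^o equation $dJ=\sqrt2\,\sigma J\dv W(dt,\cdot)$. Indeed the Stratonovich correction is proportional to the divergence of $x\mapsto\E[(W\dv W)(1,x)]$, which is a constant field. Hence the area of a transported set $S_t$ is a martingale. Its bracket grows at the rate
\[
2\sigma^2\iint_{S_t\times S_t}\E[\dv W(1,x)\dv W(1,x')]\,dx\,dx'\le C\sigma^2|S_t| ,
\]
because the covariance is bounded and has compact support. The three assertions follow.
\end{proof}

From now on
\[
\delta:=1/200 .
\]
Consider the disc $B(x,\rho)$ started at time $t_0$, and put $\rho_t:=\sqrt{\rho^2-2(t-t_0)}$. We say that this disc is \emph{regular} if its evolution $D_t$ satisfies
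\begin{equation}\label{regular}
B(x,\rho_t-\rho^{1-\delta})\subset D_t\subset B(x,\rho_t+\rho^{1-\delta})\qquad\text{for }0\le t-t_0\le\rho^2/4 .
\end{equation}
Our induction hypothesis is the following statement.

\smallskip
\noindent$(\mathrm P_\rho)$\quad For every schedule, a disc of radius $\rho$ is regular with probability at least $1-\rho^{-100}$.

\section{Main results}\label{s:main}

Let $\Gamma_t$ be the solution of \eqref{CSF} starting from $\Gamma_0$. It is smooth up to the time $T_*=|\Omega_0|/2\pi$, at which it shrinks to a point. Let $d(t,x)$ be the signed distance to $\Gamma_t$, negative inside, and set $\theta:=10^{-3}$. We have made no attempt to optimize the exponents.

\begin{theorem}[Motion by curvature at fixed noise strength]\label{th:main}
Assume \eqref{iso}. There is $\sigma_0>0$, depending only on $g$, such that the following holds for $0\le\sigma\le\sigma_0$. For every domain $\Omega_0$ and every $T<T_*$ there is $C>0$ such that, for all small $\ell$, with probability at least $1-\ell^{90}$,
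\begin{equation}\label{result}
\pm v^\ell(t,x)\ge\tfrac12\ell^\theta\qquad\text{whenever }0\le t\le T\text{ and }\pm d(t,x)\ge C\ell^\theta .
\end{equation}
In particular, on this event the Hausdorff distance between $\Gamma^\ell_t$ and $\Gamma_t$ is at most $2C\ell^\theta$ for all $t\le T$.
\end{theorem}

\begin{corollary}[Emergence and motion of the Allen--Cahn layers]\label{cor:AC}
Let the assumptions of subsection \ref{ss:assumptions} hold, and let $\sigma$, $T$, $C$ and $\ell$ be as in Theorem \ref{th:main}. Let $u^\ep$ solve \eqref{AC}, and put $t^\ep:=K\ep^2|\ln\ep|$, where $K$ is a large constant depending on $f$. Then
\[
\liminf_{\ep\to0}\ \PP\Big(|u^\ep(t,x)-a_\pm|\le\ep\ \text{ whenever }t^\ep\le t\le T,\ \pm d(t,x)\ge C\ell^\theta\Big)\ge1-\ell^{90}.
\]
\end{corollary}

By a diagonal argument, the layers also converge to $\Gamma_t$ along a suitable choice $\ell=\ell(\ep)\to0$. Both results rest on the following theorem.

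\begin{theorem}[Induction on scales]\label{th:scales}
\hfill
\begin{enumerate}
\item[(i)] For every $\bar\sigma>0$ there is $\rho_0$ with the following property. If $\sigma\le\bar\sigma$, $\rho_*\ge\rho_0$, and $(\mathrm P_\rho)$ holds for all $\rho\in[\rho_*^{1/3},\rho_*^{1-\delta}]$, then $(\mathrm P_{\rho_*})$ holds.
\item[(ii)] There is $\sigma_0>0$ such that, for $\sigma\le\sigma_0$, $(\mathrm P_\rho)$ holds for all sufficiently large $\rho$.
\end{enumerate}
\end{theorem}

The smallness of $\sigma$ is used only to start the induction. By part (i), the conclusion of Theorem \ref{th:main} holds for any $\sigma$ for which $(\mathrm P_\rho)$ can be verified on one range $[\rho_1^{1/3},\rho_1]$ with $\rho_1\ge\rho_0$. We do not know whether it holds for every $\sigma$.

We show in Section \ref{s:folds} that folds retract, and in Section \ref{s:area} that the area concentrates. These two facts are combined in Section \ref{s:induction} to prove Theorem \ref{th:scales}. Theorem \ref{th:main} and Corollary \ref{cor:AC} are deduced in Section \ref{s:conv}.

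\section{Rapid retraction of folds}\label{s:folds}

Here and in Section \ref{s:area}, we assume the hypothesis of Theorem \ref{th:scales} (i), with $\rho_*$ large. Constants depend only on $g$ and $\bar\sigma$. We set
\[
R:=\rho_*^{1-2\delta},\qquad \beta:=\delta/10 .
\]
We fix a schedule and a radius $\rho\in[\rho_*/2,2\rho_*]$, so that $R^{1.01}\le\rho\le R^{1.011}$. We study the evolution $\Omega_t$ of $B(0,\rho)$ for $0\le t\le R^2$, and write $\gamma_t:=\partial\Omega_t$.

A \emph{test disc} has its centre in $\Z^2\cap B(0,3\rho)$, an integer radius in $[R^{1/2},R^{1+3\beta}]$, and an integer starting time in $[0,R^2]$. These radii are covered by the hypothesis, and there are at most $R^6$ test discs. Hence the event $\cG$ that all of them are regular satisfies
\begin{equation}\label{PG}
\PP(\cG^c)\le R^{-44}.
\end{equation}
The rest of this section is deterministic and takes place on $\cG$.

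\subsection{Some barriers}\label{ss:barriers}

We identify $\R^2$ with $\mathbb C$ and use the coordinates $z=X+iY$ given by $x=\rho\,e^{iz/\rho}$. As long as the curve stays in the strip $|Y|\le R$, it winds once around the origin and cannot become extinct. It lifts to a continuous function $z(s,t)$, $s\in\R$, with
\[
z(s,0)=2\pi\rho s,\qquad z(s+1,t)=z(s,t)+2\pi\rho .
\]
We also write $\gamma_t$ for the lifted curve.

\begin{lemma}[Barriers]\label{lem:barrier}
Let $2R^{1/2}\le\lambda\le R^{1+2\beta}$, and let $0\le t_0\le t_1\le R^2$ with $t_1-t_0\le\lambda^2/8$. Let $z_0$ be a point with $|Y_0|\le2R$, and let $e$ be a unit vector. There is an evolving domain $D_t$, $t_0\le t\le t_1$, whose closure has a lift in the ball $|z-z_0|<4\lambda$, such that in this ball
\[
\Phi(z,t)\le-E\ \Longrightarrow\ z\in D_t,\qquad z\in\overline{D_t}\ \Longrightarrow\ \Phi(z,t)<E .
\]
Here $E:=C_0\lambda^{1-\delta}$ with $C_0$ an absolute constant, and
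\begin{gather*}
\Phi(z,t)=(z-z_0)\cdot e+q(z)-k\,(t_1-t),\\
\frac1{2\lambda}\le k\le\frac2\lambda,\qquad \frac{|z-z_0|^2}{4\lambda}\le q(z)\le\frac{|z-z_0|^2}{\lambda}.
\end{gather*}
\end{lemma}

\begin{proof}
Let $x_0$ correspond to $z_0$, and put $\omega=ix_0/\rho$. Then $|\omega|=1+o(1)$ and
\[
x-x_0=\omega(z-z_0)+\mathcal O(|z-z_0|^2/\rho).
\]
Let $c=x_0-\lambda\omega e/|\omega|$, and define
\[
\Phi:=\frac{|x-c|^2-\lambda^2-2(t_1-t)}{2\lambda|\omega|}.
\]
Since $\lambda/\rho=o(1)$, this function has the stated form, with $k=1/(\lambda|\omega|)$. Its zero set is a circle moving by \eqref{CSF}. Take the test disc started at time $\lfloor t_0\rfloor$ whose centre and radius are nearest to those of this circle, and apply \eqref{regular}.
\end{proof}

For $\vartheta,H>0$, we say that the curve satisfies the \emph{cone condition} $\cC(\vartheta,H)$ at time $t$ if
\begin{equation}\label{cone}
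|Y(s',t)-Y(s,t)|\le\vartheta\big(X(s',t)-X(s,t)\big)+H\qquad\text{for all }s\le s'.
\end{equation}
There is no absolute value on the right. Hence \eqref{cone} also says that $X$ never backtracks by more than $H/\vartheta$ along the curve.

\begin{lemma}[Displacement]\label{lem:disp}
For $t\le R^2$, the curve lies in $|Y|\le6R^{1-2\beta}$. Moreover, fix $\vartheta\in(0,1/4]$ and let $R$ be large. Suppose that $\cC(\vartheta,H)$ holds at time $t_0$, with $R^{1/2}\le H\le R$. Then, for $t_0\le t_1\le R^2$, $z'\in\gamma_{t_0}$ and $z_1\in\gamma_{t_1}$,
\begin{equation}\label{disp}
|Y'-Y_1|\le\vartheta|X'-X_1|+5\vartheta\sqrt{t_1-t_0}+4H .
\end{equation}
\end{lemma}

\begin{proof}
Let $z_1\in\gamma_{t_1}$, where $t_1$ does not exceed the exit time from the strip $|Y|<R$. Apply Lemma \ref{lem:barrier} with $e=\pm i$ and $z_0=z_1+2Ee$. Then $z_1\in D_{t_1}$. By Lemma \ref{lem:scheme} (a), $\gamma_{t_0}$ must meet $\overline{D_{t_0}}$. So, for each sign, there is $z\in\gamma_{t_0}$ with
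\begin{equation}\label{meet}
\pm(Y-Y_1)+\frac{|z-z_1|^2}{8\lambda}\le4E+\frac{2(t_1-t_0)}{\lambda}.
\end{equation}
Take $t_0=0$ and $\lambda=R^{1+2\beta}$, for which $E\le R^{1-2\beta}$. We get $|Y_1|\le6R^{1-2\beta}$, so the curve does not leave the strip.

For the second assertion, combine \eqref{meet} with $|Y'-Y|\le\vartheta|X'-X|+H$ and with $\vartheta u-u^2/(8\lambda)\le2\vartheta^2\lambda$. This gives
\[
|Y'-Y_1|\le\vartheta|X'-X_1|+H+2\vartheta^2\lambda+4E+2(t_1-t_0)/\lambda .
\]
Choose $\lambda=(\sqrt{t_1-t_0}+H)/\vartheta$. For large $R$ we have $4E\le\vartheta^2\lambda$, and \eqref{disp} follows.
\end{proof}

\subsection{Improvement of the cone condition}\label{ss:healing}

The next proposition reduces $H$ by a power of $R$, at the cost of a constant factor in the slope. The idea is to trap the two tips of a fold behind two barriers that move towards each other. Traced backward in time, the fold must then have been longer than is allowed.

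\begin{prop}[Retraction of folds]\label{prop:heal}
Let $A:=120$, fix $\vartheta\in(0,1/A]$, and let $R$ be large. Let $R^{1/2}\le H\le R^{1-\beta}$ and $t_1\le R^2$. If $\cC(\vartheta,H)$ holds on $[0,t_1]$, then $\cC(A\vartheta,HR^{-\beta})$ holds at time $t_1$.
\end{prop}

\begin{proof}
Put $H'=HR^{-\beta}$. Suppose that the conclusion fails for two points $p=z(s_p,t_1)$ and $p'=z(s_{p'},t_1)$ with $s_p<s_{p'}$. Then $(p-p')\cdot e>H'/2$ for one of the two unit vectors
\[
e=\frac{(A\vartheta,\pm1)}{\sqrt{1+A^2\vartheta^2}} .
\]
Comparing with $\cC(\vartheta,H)$, we see that $|X_p-X_{p'}|\le H/\vartheta$ and $|Y_p-Y_{p'}|\le2H$. We move the origin of the $z$-plane to the midpoint of $p$ and $p'$. Then $p\cdot e=-p'\cdot e>H'/4$. Set
\[
\lambda:=HR^{2\beta},\qquad t_0:=(t_1-6AH\lambda)_+,\qquad w:=A\vartheta\lambda/48 .
\]
For large $R$,
\begin{equation}\label{small}
E+\frac{H'^2}{\lambda}+\frac{H^2}{\vartheta^2\lambda}<\frac{H'}8 .
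\end{equation}
Indeed $\lambda\ge R^{1/2}$ gives $E\le C_0HR^{-3\beta}$, and the other two terms are $\mathcal O(HR^{-2\beta})$.

\smallskip
\emph{Step 1: location of the curve.} Let $t_0\le t\le t_1$ and $z\in\gamma_t$. By \eqref{disp} with $z_1=p$,
\[
|Y|\le\vartheta|X|+\vartheta\,\mathsf d_t,\qquad\text{where }\mathsf d_t:=5\sqrt{t_1-t}+6H/\vartheta .
\]
Note that $\mathsf d_t=\mathcal O(HR^\beta)=o(w)$. If $|X|\ge4\mathsf d_t/A$, then $|Y|\le A\vartheta|X|/2$. In this case
\begin{equation}\label{sign}
z\cdot e\ \text{ has the sign of }X,\qquad |z\cdot e|\ge A\vartheta|X|/3,\qquad |z|\le2|X| .
\end{equation}
Otherwise $|z|\le6\mathsf d_t/A$. Using $A=120$ in the second case, we obtain in both cases
\begin{equation}\label{sag}
\frac{2|z|^2}{\lambda}\le\frac{|z\cdot e|}2+\frac{t_1-t}{4\lambda}+\frac{H^2}{\vartheta^2\lambda}\qquad\text{for }z\in\gamma_t,\ |X|\le w .
\end{equation}

\smallskip
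\emph{Step 2: two barriers.} Let $D^\pm_t$ be given by Lemma \ref{lem:barrier} on $[t_0,t_1]$, with the parameter $\lambda$, the direction $\pm e$ and the base point $\pm H'e/8$. By \eqref{small}, we have $p\notin\overline{D^+_{t_1}}$ and $p'\notin\overline{D^-_{t_1}}$.

Let $z\in\gamma_t\setminus\overline{D^\pm_t}$ with $|X|\le w$. Then $\Phi(z,t)>-E$ for the corresponding barrier, so that
\[
\pm z\cdot e+\frac{2|z|^2+H'^2}{\lambda}>\frac{H'}8+\frac{t_1-t}{2\lambda}-E .
\]
By \eqref{small} and \eqref{sag}, it follows that $\pm z\cdot e+\frac12|z\cdot e|>(t_1-t)/(4\lambda)$. Therefore
\begin{equation}\label{side}
\pm z\cdot e>\frac{t_1-t}{6\lambda}\qquad\text{for }z\in\gamma_t\setminus\overline{D^\pm_t},\ |X|\le w .
\end{equation}

\smallskip
\emph{Step 3: tracing the fold backward.} Lemma \ref{lem:scheme} (b) gives a path in $\R\times[t_0,t_1]$, from $(s_p,t_1)$ to $\{t=t_0\}$, along which the curve is outside $\overline{D^+_t}$. We follow it until it first reaches $t=t_0$ or $|X|=w$. By \eqref{side}, $z\cdot e>0$ along this part.

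If it stops at $|X|=w$, then $X=w$ by \eqref{sign}. We then continue it by increasing $s$ at fixed time. The cone condition keeps $X\ge w-H/\vartheta\ge w/2$, so $z\cdot e$ remains positive. Once $s$ is so large that $z(s,t)\cdot e>AH$ for all $t\in[t_0,t_1]$, we go down to $t_0$ at fixed $s$.

In either case we obtain a path from $(s_p,t_1)$ to a point $(s^+,t_0)$, along which $z\cdot e>0$. If $t_0>0$, then moreover $z(s^+,t_0)\cdot e>AH$, by \eqref{side} and the choice of $t_0$. In the same way we obtain a path from $(s_{p'},t_1)$ to a point $(s^-,t_0)$, along which $z\cdot e<0$, with $z(s^-,t_0)\cdot e<-AH$ if $t_0>0$.

The two paths are disjoint and cross the strip $\R\times[t_0,t_1]$. Since $s_p<s_{p'}$, we must have $s^+<s^-$. Let $(\Delta X,\Delta Y):=z(s^-,t_0)-z(s^+,t_0)$. We have shown that
\[
-A\vartheta\,\Delta X+|\Delta Y|>0 ,
\]
and that this quantity exceeds $2AH$ if $t_0>0$. If $t_0=0$, this is impossible, because $\Delta Y=0$ and $\Delta X>0$. If $t_0>0$, the cone condition gives $\vartheta\Delta X\ge-H$, and bounds the same quantity by $-(A-1)\vartheta\Delta X+H\le AH$. This is again a contradiction.
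\end{proof}

\begin{prop}[The curve is almost a graph]\label{prop:graph}
On $\cG$, the condition $\cC(1,R^{1/2})$ holds for all $t\le R^2$.
\end{prop}

\begin{proof}
Let $J=999$, $\vartheta_j=A^{j-J}$ and $H_j=R^{1-(j+1)\beta}$. Then $\vartheta_J=1$ and $H_J=R^{1/2}$.

Suppose that $\cC(\vartheta_0,H_0)$ holds on $[0,t_1]$. At time $t_1$, Proposition \ref{prop:heal} gives $\vartheta_0(X(s')-X(s))\ge-H_0R^{-\beta}$ for $s\le s'$, and Lemma \ref{lem:disp} gives $|Y|\le6H_0R^{-\beta}$. So $\cC(\vartheta_0,H_0/2)$ holds at time $t_1$. The best constant $H$ in \eqref{cone} is continuous in time and vanishes at $t=0$. Hence $\cC(\vartheta_0,H_0)$ holds on $[0,R^2]$. It remains to apply Proposition \ref{prop:heal} $J$ times.
\end{proof}

\section{Concentration of the area}\label{s:area}

Set $r:=R^{1/2}$. We call a domain \emph{flat} if its boundary lies in the strip $|Y|\le R$, winds once around the origin and satisfies $\cC(1,r)$. On $\cG$, the domain $\Omega_t$ is flat for all $t\le R^2$.

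\subsection{A local sandwich}

\begin{lemma}\label{lem:sandwich}
Let $\Omega$ be flat, and let $D$ be a disc of radius $4r$ whose closure meets $\partial\Omega$. There are domains $\Omega^\pm$ such that
\[
\overline{\Omega^-}\subset\Omega\setminus\overline D,\qquad \overline\Omega\cup\overline D\subset\Omega^+,\qquad |\Omega^+\setminus\Omega^-|\le Cr^2 .
\]
\end{lemma}

\begin{proof}
Choose a lift of $\overline D$, and consider the arc of the lifted curve between its first and last visits to this lift. By $\cC(1,r)$, the arc has diameter at most $Cr$. Let $D'$ be a disc of radius $Cr$ containing this arc and $\overline D$. The rest of $\partial\Omega$ is an open arc $\Gamma'$ that misses $\overline D$.

Each side of $\Gamma'$ is adjacent to a single component of $\R^2\setminus(\partial\Omega\cup\overline D)$. Looking along the ray from the origin opposite to $D$, we see that these are the component $G^-$ of the origin and the unbounded component $G^+$. Every other component has its boundary in $D'$, and hence lies in $D'$. Thus the complement of $G^-\cup G^+$ has area at most $|D'|$.

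Since $\partial\Omega\cup\overline D$ is connected, $G^-$ and $G^+\cup\{\infty\}$ are simply connected. We exhaust them by images of discs under Riemann maps. A large member of the first exhaustion serves as $\Omega^-$, and the exterior of a large member of the second as $\Omega^+$.
\end{proof}

\subsection{The variance bound}

\begin{lemma}\label{lem:var}
For every Borel set $\Sigma\subset B(0,2\rho)$, we have $\Var|\Omega_{R^2}\cap\Sigma|\le C\rho R^{5/2}$.
\end{lemma}

\begin{proof}
Divide $[0,R^2]$ into $\lceil R\rceil$ equal intervals $[t_j,t_{j+1}]$, each of length at most $r^2$. For a domain $\Omega$ given at time $t_j$, let $U_j(\Omega)$ be the expected area of the intersection of $\Sigma$ with its evolution at time $R^2$. By Lemma \ref{lem:scheme} (a) and (d),
\begin{equation}\label{contraction}
0\le U_j(\Omega^+)-U_j(\Omega^-)\le|\Omega^+\setminus\Omega^-|\qquad\text{if }\overline{\Omega^-}\subset\Omega^+ .
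\end{equation}
The sequence $U_j(\Omega_{t_j})$ is a martingale bounded by $4\pi\rho^2$. The variance to be estimated is the sum of the expected conditional variances of its increments. By \eqref{PG}, the events that $\Omega_{t_j}$ is not flat contribute at most $1$ to this sum. It is therefore enough to fix a flat domain $\Omega$ at time $t_j$, and to prove that
\begin{equation}\label{onestep}
\Var Z\le C\rho r^3,\qquad\text{where }Z:=U_{j+1}(\Omega_{t_{j+1}}).
\end{equation}

Cover $B(0,2\rho)$ by the squares $S$ of a grid of side $r$, and regard the rest of the plane as one further block $S_\infty$. Let $Z^S$ be the value of $Z$ after $\xi$ has been resampled on $[t_j,t_{j+1}]\times S$. The Efron--Stein inequality \cite{Steele} states that
\[
\Var Z\le\frac12\sum_S\E\,(Z-Z^S)^2 .
\]
For each square $S$, let $D^S$ be the concentric disc of radius $4r$, started at time $t_j$. Let $\cG'$ be the event that all these discs are regular for the original noise. There are at most $R^2$ squares, so $\PP(\cG'^c)\le R^{-48}$, and $\cG'^c$ contributes at most $1$ to the sum. On $\cG'$, the domain $D^S_t$ contains the $2$-neighbourhood of $S$ throughout $[t_j,t_{j+1}]$. We distinguish three kinds of blocks.

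If $\overline{D^S}$ misses $\partial\Omega$, then on $\cG'$ the curve stays outside $D^S_t$. Hence $Z=Z^S$, by Lemma \ref{lem:scheme} (c).

Squares of this kind cover the circle $|x|=3\rho/2$, which the curve therefore cannot cross on $\cG'$. Hence $Z=Z^{S_\infty}$ on $\cG'$.

There remain the squares for which $\overline{D^S}$ meets $\partial\Omega$. By flatness, there are at most $C\rho/r$ of them. For such a square, take $\Omega^\pm$ from Lemma \ref{lem:sandwich} with $D=D^S$. On $\cG'$, the boundaries of $\Omega^\pm_t$ stay outside $D^S_t$, so resampling does not change $\Omega^\pm_t$. Consequently both the original and the resampled evolutions of $\Omega$ lie between the same two domains $\Omega^-_t$ and $\Omega^+_t$. By \eqref{contraction} and Lemma \ref{lem:scheme} (d),
\[
\E\big[(Z-Z^S)^2;\,\cG'\big]\le\E\,\big|\Omega^+_{t_{j+1}}\setminus\Omega^-_{t_{j+1}}\big|^2\le Cr^4 .
\]
Summing over $S$ proves \eqref{onestep}.
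\end{proof}

\subsection{Identification of the radius}

Set $\Lambda:=R^{19/20}$.

\begin{prop}[Improved accuracy]\label{prop:improved}
With probability at least $1-R^{-1/5}$,
\[
B(0,\bar\rho-C\Lambda)\subset\Omega_{R^2}\subset B(0,\bar\rho+C\Lambda),\qquad\text{where }\bar\rho:=\sqrt{\rho^2-2R^2}.
\]
\end{prop}

\begin{proof}
Divide $B(0,2\rho)$ into $N_1:=\lceil\rho/\Lambda\rceil$ equal sectors $\Sigma_i$, and let $Z_i:=|\Omega_{R^2}\cap\Sigma_i|$. By isotropy, all the $Z_i$ have the same mean. On $\cG$, the domain does not become extinct and stays in $B(0,2\rho)$. By Lemma \ref{lem:scheme} (d), we have $\E|\Omega_{R^2}|^2\le C\rho^4$, so \eqref{PG} shows that $\cG^c$ has a negligible effect on the mean area. The first formula of Lemma \ref{lem:scheme} (d) now gives
\[
\E Z_i=\frac{\pi\bar\rho^2+\mathcal O(1)}{N_1}.
\]
By Lemma \ref{lem:var} and Chebyshev's inequality, the probability that $|Z_i-\E Z_i|>\Lambda^2$ for some $i$ is at most
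\[
CN_1\,\rho R^{5/2}\Lambda^{-4}\le C\rho^2R^{5/2}\Lambda^{-5}\le CR^{-0.228}.
\]

Suppose that this does not happen and that $\cG$ occurs. Let $r_i$ be the modulus of a point of the curve in $\Sigma_i$. By flatness, every point of the curve in $\Sigma_i$ has modulus $r_i+\mathcal O(\Lambda)$. Hence $Z_i=\pi r_i^2/N_1+\mathcal O(\Lambda^2)$. Comparing with the mean, we find $r_i^2=\bar\rho^2+\mathcal O(\rho\Lambda)$, that is, $r_i=\bar\rho+\mathcal O(\Lambda)$.
\end{proof}

\section{Propagation of circles: proof of Theorem \ref{th:scales}}\label{s:induction}

Proposition \ref{prop:improved} is more accurate than the induction requires, but its probability of failure is too large. We will use it repeatedly and tolerate a bounded number of failures. The next lemma, stated in the setting of Section \ref{s:folds}, limits the damage that a failure can cause.

\begin{lemma}[A rough bound]\label{lem:rough}
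With probability at least $1-R^{-190}$, the curve stays within distance $6R$ of the circle $|x|=\rho$ for $0\le t\le R^2$.
\end{lemma}

\begin{proof}
Let $\tau_j$ be the first time at which the curve reaches distance $3jR$ from this circle, so that $\tau_0=0$. At time $\tau_j$, $j=0,1$, start discs of radius $2R$ centred on the two circles $|x|=\rho\pm3(j+1)R$, with consecutive centres at most $R$ apart. Their closures miss the curve. If all of them are regular, they cover these two circles for a time $R^2$, and then $\tau_{j+1}>\tau_j+R^2$. By $(\mathrm P_{2R})$ and the strong Markov property, this fails with conditional probability at most $C\rho R^{-100}$. Hence $\PP(\tau_2\le R^2)\le(C\rho R^{-100})^2$.
\end{proof}

\subsection{Proof of (i)}

Let $\Omega_t$ now start from $B(0,\rho_*)$. We cover $[0,\rho_*^2/4]$ by $N\le\rho_*^{4\delta}$ steps of duration $R^2$. Let $r_j^-$ be the largest and $r_j^+$ the smallest integer such that
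\[
\overline{B(0,r_j^-)}\subset\Omega_{jR^2},\qquad \overline{\Omega_{jR^2}}\subset B(0,r_j^+).
\]
We proceed as long as both radii lie in $[\rho_*/2,2\rho_*]$. At time $jR^2$ we start the two discs $B(0,r_j^\pm)$. Their evolutions keep $\partial\Omega_t$ between them.

Call the step \emph{bad} if one of the two discs violates the conclusion of Proposition \ref{prop:improved}, and \emph{lost} if one of them violates the conclusion of Lemma \ref{lem:rough}. Given the past, these events have probability at most $2R^{-1/5}$ and $2R^{-190}$. Since $2NR^{-1/5}\le\rho_*^{-1/6}$, the probability of a lost step or of at least $1000$ bad steps is at most
\[
2NR^{-190}+(2NR^{-1/5})^{1000}\le\rho_*^{-100}.
\]
Outside this event, each step satisfies
\begin{align*}
(r^+_{j+1})^2&\le(r^+_j)^2-2R^2+C\rho_*\Delta_j,\\
(r^-_{j+1})^2&\ge(r^-_j)^2-2R^2-C\rho_*\Delta_j,
\end{align*}
where $\Delta_j=R$ for a bad step and $\Delta_j=\Lambda$ otherwise. As $N\Lambda\le R$, the sum of the $\Delta_j$ is at most $1001R$. Since $r_j^-\le r_j^+$, both radii stay within $CR$ of $\sqrt{\rho_*^2-2jR^2}$. In particular they never leave $[\rho_*/2,2\rho_*]$.

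Inside a step that is not lost, there is a further error of at most $CR$. Finally $CR=C\rho_*^{1-2\delta}\le\rho_*^{1-\delta}$ for large $\rho_*$. This proves $(\mathrm P_{\rho_*})$. \qed

\subsection{Proof of (ii)}

Take $\rho_0$ from (i) with $\bar\sigma=1$, and enlarge it if necessary. By (i) and induction, it is enough to prove $(\mathrm P_\rho)$ for $\rho_0^{1/3}\le\rho\le\rho_0$.

Let $\psi_t$ be the composition of the flows of the noise intervals up to time $t$. As a process, it has the law of the flow of $W$ run to a time at most $\sigma^2(t+1)$. That flow is continuous in $C^2_{\rm loc}$ and starts from the identity. So, given $\eta>0$, there is $\sigma_0\in(0,1]$ such that for $\sigma\le\sigma_0$ and every schedule,
\[
\sup_{t\le\rho_0^2}\|\psi_t-\mathrm{id}\|_{C^2(B(0,2\rho_0))}\le\eta
\]
with probability at least $1-\rho_0^{-100}$.

On this event, let $\gamma$ be the evolution of the circle $|x|=\rho$, and consider the maximum and the minimum of $|\psi_t^{-1}\gamma|^2$ along the curve. They are constant during noise intervals. The operator $F_{\psi_t,0}$ applied to $|x|^2$ equals $2+\mathcal O(\eta\rho_0)$. By the maximum principle, it follows that
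\[
|\psi_t^{-1}\gamma(s,t)|^2=\rho^2-2\mathsf c(t)+\mathcal O(\eta\rho_0^3)\qquad\text{for }t\le\rho^2/4 .
\]
With $\eta=\rho_0^{-3}$, this implies \eqref{regular}. \qed

\section{Description of the interface and of the layers}\label{s:conv}

\subsection{Proof of Theorem \ref{th:main}}

We return to the original variables and rescale the scheme accordingly. Put $\eta:=\ell^\theta=\ell^{\delta/5}$. In a fixed neighbourhood of $\Gamma_t$, $t\le T$, the function $d$ is smooth and $|\partial_td-\Delta d|\le L_0|d|$. Let $L:=L_0+1$. In this proof, constants may depend on $\Gamma_0$ and $T$.

\smallskip
\emph{Step 1: barriers.} Consider all discs with centre in $\ell\Z^2\cap B(0,C/\eta)$, radius in $\ell\Z\cap[1/C,C/\eta]$, and starting time in $\ell^2\Z\cap[0,T]$, where $C$ is large. There are at most $\ell^{-6}$ of them. By Theorem \ref{th:scales} (ii), for any given schedule they are all regular with probability at least $1-\ell^{90}$.

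On this event, take any circle moving by \eqref{CSF}, whose radius is between a fixed positive constant and $10/\eta$, on a time interval of length at most $\eta^2$. It is followed by an evolving curve of the scheme, with an error at most $C\eta^{-1}\ell^\delta=C\eta^4$.

\smallskip
\emph{Step 2: the scheme.} Let $\gamma_t$ be the evolution of either of the curves $\{d(0,\cdot)=\pm\eta/2\}$. We claim that, on the event of Step 1,
\begin{equation}\label{tube}
|d(t,x)|<\eta e^{Lt}\qquad\text{for }x\in\gamma_t,\ t\le T .
\end{equation}
As long as this holds, $\gamma_t$ winds once around the tubular neighbourhood of $\Gamma_t$, and does not become extinct.

Suppose that \eqref{tube} first fails at time $t_1$, at a point $x_1\in\gamma_{t_1}$. For one of the two functions $\varphi=\pm d-\eta e^{Lt}$ we then have $\varphi(t_1,x_1)=0$, while $\varphi\le0$ on $\gamma_t$ for $t\le t_1$. At $(t_1,x_1)$, put $n_1=\nabla\varphi$ and $K_1=\Delta\varphi$. At this point
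\[
|n_1|=1,\qquad \nabla^2\varphi=K_1\,n_1^\perp\otimes n_1^\perp,\qquad \partial_t\varphi\le K_1-\eta .
\]
Choose $k\in\{K_1-\eta/4,\,K_1-\eta/2\}$ with $|k|\ge\eta/8$. With $y=x-x_1$ and $\tau=t_1-t$, define
\[
\Phi(t,x):=y\cdot n_1+\tfrac k2|y|^2-k\tau .
\]
The level sets of $\Phi$ near the level $0$ are circles of radius about $1/|k|$ moving by \eqref{CSF}.

Let $w=c_1\eta$, where $c_1$ is a small constant, and let $t_0=(t_1-w^2)_+$. For $|y|\le w$ and $t_0\le t\le t_1$, Taylor's formula gives
\[
\Phi-\varphi\le C(y\cdot n_1)^2-\big(\tfrac\eta8-Cw\big)(|y|^2+\tau),\qquad y\cdot n_1=\varphi+\mathcal O(|y|^2+\tau).
\]
Since $|\varphi|\le Cw$ there and $\varphi\le0$ on $\gamma_t$, we deduce that
\[
\Phi\le\tfrac12\varphi-\tfrac\eta{16}(|y|^2+\tau)\qquad\text{on }\gamma_t\cap\{|y|\le w\}.
\]
Also $\varphi\le-\eta/2$ on the initial curve. Hence
\begin{equation}\label{parabolic}
\Phi\le-\eta w^2/16\qquad\text{on }\gamma_t\cap\{|y|\le w\},\ \text{ if }|y|=w\text{ or }t=t_0 .
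\end{equation}

By Step 1, there is an evolving curve within $C\eta^4=o(\eta w^2)$ of the circle $\{\Phi=-\eta w^2/32\}$ on $[t_0,t_1]$. Let $O_t$ be the side of this curve on which $\Phi$ is larger. Then $x_1\in O_{t_1}$, and $\Phi>-\eta w^2/16$ on $O_t$. By Lemma \ref{lem:scheme} (b), we can move continuously from $x_1$ to time $t_0$, through points of $\gamma_t\cap O_t$. This path must reach $|y|=w$ or $t=t_0$, which contradicts \eqref{parabolic}. So \eqref{tube} holds. In particular both curves stay in the region where $\chi=1$, and the cutoff does not affect them.

\smallskip
\emph{Step 3: removal of the splitting.} For small $h>0$, let $\hat v^h$ solve \eqref{LS2} with $\phi_t$ replaced by $\phi_{h\lfloor t/h\rfloor}$. Level-set and classical solutions of \eqref{CSF} agree while the latter are smooth \cite{ES}. So, at the times $jh$, the level sets $\{\hat v^h\circ\phi_{jh}^{-1}=\pm\eta/2\}$ are obtained from the curves of Step 2 by alternating \eqref{CSF} for a time $h$ with increments of the flow. In law, this is the scheme for a suitable schedule.

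By Step 2, with probability at least $1-\ell^{90}$,
\[
\pm\hat v^h\big(jh,\phi_{jh}^{-1}(x)\big)\ge\eta/2\qquad\text{whenever }jh\le T\text{ and }\pm d(jh,x)\ge\eta e^{LT}.
\]
Take a sequence $h\to0$. By Fatou's lemma, with probability at least $1-\ell^{90}$ this holds for infinitely many of its terms. By Lemma \ref{lem:stab} and continuity, we obtain \eqref{result} with $C=2e^{LT}$. The bound on the Hausdorff distance follows, because $v^\ell$ changes sign on each normal segment of the tube. \qed

\subsection{Proof of Corollary \ref{cor:AC}}

We fix $\ell$ and put $\mu:=\ell^\theta/2$. By Theorem \ref{th:main}, it suffices to show that, with probability tending to one,
\begin{equation}\label{goal}
|u^\ep-a_\pm|\le\ep\qquad\text{on }\{\pm v^\ell\ge\mu,\ t^\ep\le t\le T\}.
\end{equation}
Passing to subsequences, we may assume that \eqref{mild} holds almost surely and argue for a fixed realization. We follow the method of \cite{ESS,BSS}.

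\smallskip
\emph{Step 1: emergence of the layers.} Compare $u^\ep$ with solutions of $\ep^2y'=f(y)$. If $K$ is large, this gives
\[
a_--\ep^2\le u^\ep\le a_++\ep^2\qquad\text{for }t\ge t^\ep .
\]
Next suppose that $u_0\le y(0)<a$ on a ball $B(x_0,\varsigma)$. The difference $u^\ep-y$ solves a linear equation whose zeroth-order coefficient is $\mathcal O(\ep^{-2})$ and whose drift is at most $1/\ep$. By the maximum principle,
\[
u^\ep(t,x)-y(t)\le C\,e^{Ct/\ep^2-\varsigma/(2\ep)}\sum_{i=1}^2\cosh\frac{(x-x_0)_i}{\ep}.
\]
Hence $u^\ep(t^\ep,\cdot)\le a_-+2\ep^2$ on any given compact subset of $\Omega_0$, for small $\ep$. Likewise $u^\ep(t^\ep,\cdot)\ge a_+-2\ep^2$ outside any given neighbourhood of $\overline{\Omega_0}$.

\smallskip
\emph{Step 2: a supersolution.} Put $\alpha:=\ep^{(1-\gamma)/4}$ and $\zeta:=\ep^{(1+\gamma)/2}$. Let $v^\ep$ solve
\[
\partial_tv+b^\ep\cdot\nabla v=|\nabla v|\dv\Big(\frac{\nabla v}{|\nabla v|}\Big)+\alpha|\nabla v|,\qquad v(0)=v_0 .
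\]
By Lemma \ref{lem:stab} and \eqref{mild}, $v^\ep\to v^\ell$ uniformly. Let $d^\ep(t,\cdot)$ be the distance to the set $\{v^\ep(t,\cdot)\le-\mu/2\}$, equal to $+\infty$ if this set is empty. We use the standard properties of this function \cite[Section 2]{ESS}, \cite[Theorem 3.1]{BSS}. It is lower semicontinuous, and continuous from the left in time. Where it is positive and finite, it satisfies in the viscosity sense
\[
|\nabla d^\ep|=1,\qquad \partial_td^\ep+b^\ep\cdot\nabla d^\ep-\Delta d^\ep\ge\alpha-\|\nabla b^\ep\|_\infty\,d^\ep .
\]
By \eqref{mild}, the right-hand side is at least $\alpha/2$ where $d^\ep\le3\zeta$.

Let $U_0$ be the increasing solution of $U_0''+f(U_0)=0$ with $U_0(\pm\infty)=a_\pm$ and $U_0(0)=a$. It converges exponentially fast. So there is a nondecreasing function $\tilde U_0$, constant on each of the half-lines $\pm z\ge\zeta/\ep$, with $\|\tilde U_0-U_0\|_{C^2}\le\ep^3$. Since $U_0'>0$ and $f'(a_\pm)<0$, there are $c,c'>0$ such that $\frac12U_0'-cf'(U_0)\ge c'$ on $\R$. Define
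\[
u^+:=\tilde U_0\Big(\frac{d^\ep-2\zeta}{\ep}\Big)+c\alpha\ep .
\]
This is a nondecreasing function of $d^\ep$ which is constant for $d^\ep\le\zeta$ and for $d^\ep\ge3\zeta$. As in \cite[Section 3]{ESS}, the chain rule therefore applies in the viscosity sense, and gives
\begin{align*}
\partial_tu^++b^\ep\cdot\nabla u^+-\Delta u^+-\frac1{\ep^2}f(u^+)
&\ge\frac\alpha\ep\Big(\frac12U_0'-cf'(U_0)\Big)-C\\
&\ge\frac{c'\alpha}\ep-C>0 .
\end{align*}

\smallskip
\emph{Step 3: comparison.} For small $\ep$, the set $\{d^\ep(t^\ep,\cdot)\le3\zeta\}$ lies in a fixed compact subset of $\Omega_0$. Since $\alpha\ep\gg\ep^2$, Step 1 gives $u^\ep\le u^+$ at time $t^\ep$. By the comparison principle, the same holds on $[t^\ep,T]$. Where $v^\ell\le-\mu$ we have $d^\ep=0$, and hence $a_--\ep^2\le u^\ep\le a_-+\ep$.

The estimate on $\{v^\ell\ge\mu\}$ is obtained in the same way, with $-\alpha$ in place of $\alpha$ and with the distance to $\{v^\ep\ge\mu/2\}$. This proves \eqref{goal} and the corollary. \qed

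\end{document}
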